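\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{rmk}[theorem]{Remark}

\newcommand{\bR}{{\mathbb R}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\norm}[1]{\lVert#1\rVert}

\begin{document}

\title{Special Lagrangian surfaces and almost toric fibers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Hyperk\"ahler rotation gives the K3 surface special Lagrangian fibrations, and generically these are almost toric. We ask which Lagrangian surfaces are Hamiltonian isotopic to a fiber or, in any genus, to a special Lagrangian. The main result is that an almost calibrated Lagrangian in a closed hyperk\"ahler four-manifold is Hamiltonian isotopic to a special Lagrangian unless it degenerates within its own range of angles. This is the existence statement of the Thomas--Yau conjecture in complex dimension two, under their phase condition, with degenerations in the role of connected sums. No symmetry or curvature bound is assumed.

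The proof replaces mean curvature flow by a path of elliptic equations whose solutions are pseudoholomorphic curves.
\end{abstract}

\section{Introduction}

The K3 surface enters Leung and Symington's classification of closed almost toric four-manifolds~\cite{LS} through hyperk\"ahler rotation. The fibers of an elliptic fibration, holomorphic for one complex structure, are special Lagrangian for another. These are the fibrations of the Strominger--Yau--Zaslow picture of mirror symmetry~\cite{SYZ}. There are now good methods for constructing and modifying almost toric fibrations (cf.~\cite{CG},~\cite{Schmitz}), but it is much harder to recognize their fibers among all Lagrangian tori in a K3 surface. This is one case of a question of Thomas and Yau (\cite{Thomas},~\cite{TY}): which Hamiltonian isotopy classes contain a special Lagrangian?

An oriented Lagrangian surface $L$ in a hyperk\"ahler four-manifold carries an angle function. It is special if the angle is constant, and almost calibrated if the angle varies by less than $\pi$. Thomas and Yau conjectured that mean curvature flow makes the angle constant, provided $L$ cannot break into pieces whose phases lie within its range of angles. Our main result (Theorem~\ref{main.thm}) produces the special Lagrangian under a hypothesis of this form. A second theorem (Theorem~\ref{class.thm}) replaces that hypothesis by conditions on periods, which hold for very general data. The results are collected in Table~\ref{results.table}.

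\begin{table}[ht]
\centering\small
\begin{tabular}{|c|c|c|c|}
\hline
$X$ & $L$ & Hypotheses & $L$ is Hamiltonian isotopic to \\
\hline\hline
K3 or $T^4$ & any genus & stable & a special Lagrangian \\ \hline
$T^4$ & torus & none & a linear torus \\ \hline
K3 & sphere & indecomposable class & the special sphere in its class \\ \hline
K3 & torus & indecomposable nodal class, & a fiber of an almost toric \\
 & & $L$ non-resonant & special Lagrangian fibration \\ \hline
K3 & genus $\ge2$ & indecomposable nodal class, & a special Lagrangian \\
 & & generic flux & \\ \hline
\end{tabular}
\caption{Almost calibrated Lagrangian surfaces $L\subset X$}
\label{results.table}
\end{table}

In this dimension, special Lagrangian cycles in a given \emph{homology} class are supplied by the Riemann--Roch theorem. The difficulty is to reach one by a Hamiltonian isotopy. The conjecture has been proved for Lagrangians with symmetry by Thomas and Yau~\cite{TY} and by Lotay and Oliveira~\cite{LO}. Lotay, Schulze and Sz\'ekelyhidi~\cite{LSS} analyzed the flow of surfaces at singularities modeled on two transverse planes, and Neves~\cite{Neves} showed that singularities are common once the bound on the angle is dropped. Joyce~\cite{Joyce} and Li~\cite{Li} have reformulated the conjecture in terms of the Fukaya category, and Li discusses variational and continuity approaches to it. Stoppa~\cite{Stoppa} recently used mirror symmetry to obtain a result of Thomas--Yau--Joyce type for Lagrangian spheres in K3 surfaces. On the Floer-theoretic side, Abouzaid and Smith~\cite{AS} showed that Maslov zero tori in the standard $T^4$ are indistinguishable from linear ones.

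Two ideas used here are borrowed. The first is that elliptic Monge--Amp\`ere equations in two variables are equations for pseudoholomorphic curves (Gromov~\cite{Gromov}, Labourie~\cite{Labourie}). The second is that one can isotope a surface by deforming an almost complex structure for which it is holomorphic, as in work on the symplectic isotopy problem (\cite{Gromov},~\cite{ST}). What is new is a deformation along which the curve stays Lagrangian, moves by a Hamiltonian isotopy, and has a shrinking range of angles.

\section{Background and results}\label{results.sec}

Let $X$ be a closed hyperk\"ahler four-manifold, so a K3 surface or a flat torus. Denote its complex structures by $I_1,I_2,I_3$ and its K\"ahler forms by $\omega_1,\omega_2,\omega_3$. Put
\[
\omega=\omega_3,\qquad I=I_3,\qquad \Omega=\omega_1+i\omega_2,\qquad Z(\gamma)=\int_\gamma\Omega\quad\text{for }\gamma\in H_2(X;\bZ).
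\]
A \emph{Lagrangian} will mean a closed, connected, oriented, embedded surface on which $\omega$ vanishes. If it has genus $g$, its self-intersection number is $2g-2$. A Lagrangian isotopy is \emph{exact} if its normal velocity has the form $I\nabla f_t$. Exact isotopies are induced by Hamiltonian isotopies of $X$.

\begin{defn}
The \emph{angle} $\theta_L$ of a Lagrangian $L$ is defined by $\Omega|_L=e^{i\theta_L}\,dA$. We call $L$ \emph{almost calibrated} if $\theta_L$ is a real-valued function with $\max\theta_L-\min\theta_L<\pi$, and \emph{special} if $\theta_L$ is constant.
\end{defn}

A smooth function $\Theta:X\to\bR$ defines an almost complex structure
\begin{equation}\label{J.eq}
J_\Theta=\cos\Theta\,I_1+\sin\Theta\,I_2 .
\end{equation}
Its holomorphic curves are exactly the Lagrangians of angle $\Theta$ (Lemma~\ref{rotation.lem}). They provide a natural class of singular Lagrangians.

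\begin{defn}\label{cycle.defn}
A \emph{cycle of angle $\Theta$} is a finite sum $C=\sum m_iC_i$ of distinct irreducible closed $J_\Theta$-holomorphic curves, with positive integers $m_i$. It is \emph{smooth} if it is a single embedded curve with multiplicity one, and \emph{singular} otherwise.

A Lagrangian $L$ \emph{degenerates} to $C$ if there are Lagrangians $L_k$ and smooth functions $\Theta_k\to\Theta$ in $C^\infty(X)$ such that
\begin{enumerate}
\item each $L_k$ is Hamiltonian isotopic to $L$ and has angle $\Theta_k|_{L_k}$, and
\item the $L_k$ converge in Gromov's sense to a stable map whose image, counted with multiplicity, is $C$.
\end{enumerate}
\end{defn}

The model is a Lagrangian connected sum $L_1\#L_2$, which collapses to $L_1+L_2$ as its neck shrinks.

\begin{defn}\label{stable.defn}
An almost calibrated Lagrangian $L$ is \emph{stable} if it does not degenerate to a singular cycle of angle $\Theta$ with $\min\theta_L<\Theta<\max\theta_L$.
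\end{defn}

Our main theorem is the following.

\begin{theorem}\label{main.thm}
Every stable almost calibrated Lagrangian in a closed hyperk\"ahler four-manifold is Hamiltonian isotopic, through almost calibrated Lagrangians, to a special Lagrangian.
\end{theorem}

A special Lagrangian is stable, its interval of angles being empty. So a Hamiltonian isotopy class contains a special Lagrangian if and only if it contains a stable almost calibrated one.

\begin{rmk}
Condition (7.1) of~\cite{TY} asks that $L$ not be Hamiltonian isotopic to a graded connected sum $L_1\#L_2$ with both $\arg Z(L_i)$ between $\min\theta_L$ and $\max\theta_L$. Definition~\ref{stable.defn} differs in two ways. It tests only against limits whose angle lies in this interval at every point. On the other hand, it admits limits with multiple or singular components, including those where a non-separating neck has pinched. We make no claim about the convergence of mean curvature flow.
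\end{rmk}

To apply the theorem we need conditions that can be checked.

\begin{defn}
Let $b-a\le\pi$. A class in $H_2(X;\bZ)$ is \emph{decomposable over $(a,b)$} if it is a sum of two or more classes $\gamma_i$ with
\[
\omega(\gamma_i)=0,\qquad \gamma_i^2\ge-2,\qquad Z(\gamma_i)\in\{re^{i\phi}: r>0,\ a<\phi<b\}.
\]
The class $[L]$ of an almost calibrated Lagrangian is \emph{nodal} if every irreducible rational curve in this class, for the complex structure $J_\phi$ with $\phi=\arg Z(L)$, has only ordinary double points.
\end{defn}

\begin{defn}
A Lagrangian $L$ is \emph{resonant} if some nonzero class in $H_1(L;\bZ)$ bounds a two-chain in $X$ of zero symplectic area.
\end{defn}

For small $\xi\in H^1(L;\bR)$, let $L_\xi$ be the graph of a small closed one-form of class $\xi$ in a Weinstein neighborhood of $L$. It is well defined up to Hamiltonian isotopy. The $\xi$ for which $L_\xi$ is resonant lie in countably many hyperplanes.

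\begin{theorem}\label{class.thm}
Let $L\subset X$ be a Lagrangian whose angle takes values in $(a,b)$, where $b-a\le\pi$.

(i) If $X$ and $L$ are tori, then $L$ is Hamiltonian isotopic to a linear torus.

\noindent Suppose now that $X$ is a K3 surface and $[L]$ is indecomposable over $(a,b)$.

(ii) If $L$ is a sphere, it is Hamiltonian isotopic to the unique special Lagrangian in its homology class.

(iii) If $L$ is a torus, then $[L]$ is the fiber class of a special Lagrangian fibration. If $[L]$ is nodal, this fibration is almost toric. If moreover $L$ is non-resonant, then $L$ is Hamiltonian isotopic to one of its fibers.

(iv) If $L$ has positive genus and $[L]$ is nodal, then $L_\xi$ is Hamiltonian isotopic to a special Lagrangian for almost every small $\xi$.
\end{theorem}

The hypotheses on a primitive class can always be achieved by a small change of the hyperk\"ahler structure. This gives an unknottedness theorem.

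\begin{cor}\label{smooth.cor}
An almost calibrated Lagrangian in a K3 surface with primitive homology class is smoothly isotopic to a complex curve, for some complex structure on the K3 surface.
\end{cor}

Primitivity is automatic for spheres, and for tori by a theorem of Entov and Verbitsky~\cite{EV}.

The proofs have two main steps. First we extend $\theta_L$ to a function $\Theta$ on $X$ and solve
\begin{equation}\label{path.eq}
\theta_{L_t}=(t\Theta+c_t)|_{L_t}
\end{equation}
for an exact isotopy $L_t$ and constants $c_t$, as $t$ decreases from $1$ to $0$. The maximum principle makes the linearized equation invertible, and Gromov compactness describes the only way in which the solution can stop. This proves Theorem~\ref{main.thm}. The second step shows that a degeneration to an irreducible curve forces a condition on symplectic areas which almost never holds.

\section{Lagrangians from the angle}

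\subsection{Hyperk\"ahler rotation by a variable angle}

\begin{lemma}\label{rotation.lem}
An oriented surface is $J_\Theta$-holomorphic if and only if it is Lagrangian with angle $\Theta$. If $\max\Theta-\min\Theta<\pi$, then $J_\Theta$ is tamed by $\operatorname{Re}(e^{-im}\Omega)$, where $m$ is the midpoint of the range of $\Theta$.
\end{lemma}

\begin{proof}
Let $e,e'$ be an oriented orthonormal basis of a tangent plane. Since $e,I_1e,I_2e,I_3e$ is an orthonormal basis, $e'=\sum_j\omega_j(e,e')I_je$. So $e'=J_\Theta e$ exactly when $\omega(e,e')=0$ and $\Omega(e,e')=e^{i\Theta}$. For the second statement,
\[
\operatorname{Re}(e^{-im}\Omega)(v,J_\Theta v)=\cos(\Theta-m)\,|v|^2. \qedhere
\]
\end{proof}

We use two standard properties of closed pseudoholomorphic curves in dimension four~\cite{MW}. Distinct local branches intersect positively. Also, since $c_1(X,J_\Theta)=0$, an irreducible curve $C$ of geometric genus $h$ satisfies the adjunction formula
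\begin{equation}\label{adj.eq}
C^2=2h-2+2\delta,
\end{equation}
where $\delta\ge0$ vanishes if and only if $C$ is embedded. The singular points are finite in number.

\begin{lemma}\label{limit.lem}
Suppose $\Theta_k\to\Theta$ in $C^\infty(X)$ and $\max\Theta-\min\Theta<\pi$. Let $L_k$ be Lagrangians of angle $\Theta_k$ in a fixed homology class. Then their areas and mean curvatures are uniformly bounded, and a subsequence converges to a cycle $C$ of angle $\Theta$. The convergence is smooth near each point at which $C$ is smooth and has multiplicity one.
\end{lemma}

\begin{proof}
The area bound follows from Lemma~\ref{rotation.lem}, and the genus is determined by the homology class. So Gromov's compactness theorem~\cite{Gromov} gives a subsequence converging to a stable map, with no loss of area.

The mean curvature vector of a Lagrangian is $I\nabla\theta$~\cite{HL}, so it is bounded by $\sup|d\Theta_k|$. By Allard's theorem~\cite{Allard}, surfaces with bounded mean curvature that converge as varifolds to a smooth surface of multiplicity one converge as $C^{1,\alpha}$ graphs. Elliptic regularity improves this to smooth convergence.
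\end{proof}

\subsection{The linearized equation}

Suppose $L$ has angle $\Theta|_L$. Under a normal variation $V=I\nabla f$ we have, because $\Omega$ is closed and of type $(2,0)$,
\[
(\mathcal L_V\Omega)|_L=i\,d\bigl(e^{i\theta_L}\iota_{\nabla f}\,dA\bigr)
=e^{i\theta_L}\bigl(i\Delta f-\langle\nabla\theta_L,\nabla f\rangle\bigr)\,dA ,
\]
where $\Delta=\operatorname{div}\nabla$. So the angle varies by $\Delta f$, and the linearization of $\theta_L-\Theta|_L$ is
\begin{equation}\label{P.eq}
P_\Theta f=\Delta f-d\Theta(I\nabla f).
\end{equation}
This operator has no term of order zero.

\begin{lemma}\label{linear.lem}
The map $(f,c)\mapsto P_\Theta f-c$ is an isomorphism from $(C^{2,\alpha}(L)/\bR)\oplus\bR$ to $C^{0,\alpha}(L)$. If $P_\Theta f=\psi+c$, then $\min\psi\le-c\le\max\psi$, and both inequalities are strict unless $\psi$ is constant.
\end{lemma}

\begin{proof}
If $\psi+c$ does not change sign, the strong maximum principle on the closed connected surface $L$ makes $f$ constant, so $\psi+c=0$. This proves the second statement. Taking $\psi=0$ shows that the map is injective, and it is Fredholm of index zero.
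\end{proof}

The next statement is the analog of McLean's theorem~\cite{McLean} for a prescribed angle.

\begin{prop}\label{local.prop}
Suppose $L$ has angle $\Theta_0|_L$, and fix a Weinstein neighborhood of $L$. For every $\Theta$ near $\Theta_0$ and every small $\xi\in H^1(L;\bR)$ there are a unique small constant $c$ and a unique small closed one-form of class $\xi$ whose graph has angle $\Theta+c$. The solution depends smoothly on $\Theta$ and $\xi$.
\end{prop}

\begin{proof}
Write the form as $\alpha_\xi+df$, with $\alpha_\xi$ harmonic. Apply the implicit function theorem in the unknowns $(f,c)$, using Lemma~\ref{linear.lem}. Solutions are smooth by elliptic regularity.
\end{proof}

\subsection{Straightening the angle}

\begin{prop}\label{path.prop}
Let $\Theta$ be a smooth function on $X$ with $\max\Theta-\min\Theta<\pi$, and let $L_1$ be a Lagrangian of angle $\Theta+c_1$. Then there is a unique maximal exact isotopy $L_t$, with constants $c_t$, that solves Equation~\ref{path.eq} for $t\le1$, $t\geq 0$. It has the following properties.
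\begin{enumerate}
\item The range of $t\Theta+c_t$ on $X$ shrinks as $t$ decreases. If $\Theta|_{L_1}$ is not constant, then for $t<1$ it lies in the interior of the range of $\Theta+c_1$.
\item Either the isotopy is defined on $[0,1]$, and then $L_0$ is special, or it is defined on $(t_0,1]$ for some $t_0\in[0,1)$. In the second case $c_t$ has a limit $c_{t_0}$, and every sequence $t_k\to t_0$ has a subsequence along which $L_{t_k}$ converges to a singular cycle of angle $t_0\Theta+c_{t_0}$.
\end{enumerate}
\end{prop}

\begin{proof}
Consider all triples $(t,c,L')$, with $t\in\bR$, such that $L'$ has angle $t\Theta+c$. By Proposition~\ref{local.prop} they form a manifold with local coordinates $(t,\xi)$. A family of graphs is an exact isotopy precisely when its class $\xi$ is constant. So the exact isotopies solving Equation~\ref{path.eq} are the integral curves of a smooth vector field, given in each chart by $\partial/\partial t$. This proves existence and uniqueness.

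Let $I\nabla f_t$ be the normal velocity. Differentiating Equation~\ref{path.eq} gives
\begin{equation}\label{velocity.eq}
P_{t\Theta}f_t=\Theta|_{L_t}+\dot c_t .
\end{equation}
By Lemma~\ref{linear.lem}, $\min_X\Theta\le-\dot c_t\le\max_X\Theta$. Hence $t\max\Theta+c_t$ is nondecreasing in $t$ and $t\min\Theta+c_t$ is nonincreasing. If $\Theta|_{L_1}$ is not constant, the inequalities are strict near $t=1$. This proves~(1), and shows that $c_t$ is Lipschitz.

Suppose the integral curve exists only for $t>t_0\ge0$. Lemma~\ref{limit.lem} provides the convergent subsequences. If a limit were a smooth cycle $C$, the convergence would be smooth, so the triples $(t_k,c_{t_k},L_{t_k})$ would converge to $(t_0,c_{t_0},C)$ in the manifold above. Near that point integral curves exist for a uniform time. Ours would then extend past $t_0$, a contradiction.
\end{proof}

We call $L_t$ the \emph{straightening path} of $L_1$ with respect to $\Theta$.

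\section{Irreducible degenerations}\label{irred.sec}

In this section $X$ is a K3 surface and $L_t$ is a straightening path that stops at $t_0$. We assume that every limit cycle in Proposition~\ref{path.prop} is irreducible and has multiplicity one.

\subsection{Uniqueness of the limit}

We want to compare areas of disks on $L_1$ with areas of disks on the limit. Convergence along a subsequence is not enough for this, because the group of areas may be dense in $\bR$. We therefore show that the whole path converges.

\begin{lemma}\label{converge.lem}
The limit cycle $C$ is independent of the subsequence. Consequently $L_t\to C$ as $t\to t_0$, smoothly away from the singular points of $C$.
\end{lemma}

\begin{proof}
Normalize $f_t$ to have mean zero, and write $\norm{\cdot}$ for the norm of $L^2(L_t)$. The right side of Equation~\ref{velocity.eq} and the first-order coefficient of $P_{t\Theta}$ are uniformly bounded. Multiplying by $f_t$ and integrating gives $\norm{\nabla f_t}^2\le K\norm{f_t}(1+\norm{\nabla f_t})$, and hence
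\begin{equation}\label{energy.eq}
\norm{\nabla f_t}\le K'(1+\norm{f_t}).
\end{equation}

We claim that $\norm{f_t}$ is bounded. Otherwise choose $t_k\to t_0$ with $\norm{f_{t_k}}\to\infty$ and with $L_{t_k}$ converging to a cycle $C$. The functions $w_k=f_{t_k}/\norm{f_{t_k}}$ are bounded in $W^{1,2}$ by Inequality~\ref{energy.eq}. Since the mean curvatures are bounded, the Michael--Simon inequality~\cite{MS} reads
\[
\norm{v}_{L^2}\le K\bigl(\norm{\nabla v}_{L^1}+\norm{v}_{L^1}\bigr)
\]
with $K$ independent of $k$. Applied to $v=w_k^2$, it bounds $w_k$ in $L^4$.

By elliptic estimates, a subsequence converges on compact subsets of the smooth part of $C$ to a function $w$ with finite Dirichlet integral and $P_{t_0\Theta}w=0$. The area of $L_{t_k}$ near the singular points is uniformly small. So the $L^4$ bound gives $\int_C w=0$ and $\int_C w^2=1$.

In a conformal coordinate on the normalization of $C$, the equation for $w$ has the form $\Delta_0w+\mathbf b\cdot\nabla w=0$ with $\mathbf b$ bounded. Points have zero capacity, so $w$ is a weak solution on the entire normalization. That surface is closed and connected, so $w$ is constant by the maximum principle. This is impossible, and the claim follows.

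Now Inequality~\ref{energy.eq} bounds $\int_{L_t}|\nabla f_t|$. For any two-form $\sigma$ on $X$,
\[
\Bigl|\frac{d}{dt}\int_{L_t}\sigma\Bigr|\le\sup|d\sigma|\int_{L_t}|\nabla f_t| .
\]
So $L_t$ converges as a current, which determines $C$. The last statement follows from Lemma~\ref{limit.lem}.
\end{proof}

Let $\Gamma\subset\bR$ be the countable group $\omega(H_2(X;\bZ))$. The \emph{action} $A(\gamma)\in\bR/\Gamma$ of a loop $\gamma\subset X$ is the symplectic area of a spanning disk. On a Lagrangian it defines a homomorphism $A_L:H_1(L;\bZ)\to\bR/\Gamma$, which is injective exactly when $L$ is non-resonant. With a suitable sign convention,
\begin{equation}\label{flux.eq}
A_{L_\xi}=A_L+\xi .
\end{equation}

By Lemma~\ref{converge.lem}, a loop $\gamma$ in the smooth part of $C$ is the limit of a continuous family of loops $\gamma_t\subset L_t$, $t_0<t\le1$. The isotopy is exact, so this family sweeps out zero area and
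\begin{equation}\label{action.eq}
A(\gamma)=A(\gamma_1).
\end{equation}

\subsection{Singular points with several branches}

\begin{lemma}\label{node.lem}
If $C$ has a point with two or more local branches, then $L_1$ is resonant.
\end{lemma}

\begin{proof}
Take a small ball $B$ around the point. The link $C\cap\partial B$ has one component for each branch, and any two components have positive linking number. Let $\gamma$ be one of them. It bounds a Lagrangian disk in $C$, so $A(\gamma_1)=0$ by Equation~\ref{action.eq}. It remains to show that $\gamma_t$ is homologically nontrivial in $L_t$.

For $t$ near $t_0$, the link $L_t\cap\partial B$ is close to $C\cap\partial B$, and we may take $\gamma_t$ to be one of its components. The component of $L_t\cap B$ containing $\gamma_t$ has another boundary circle. Otherwise, since $L_t$ is embedded, $\gamma_t$ would have linking number zero with the rest of the link. On the other hand, the smooth part of $C-B$ is connected, so all the boundary circles can be joined in $L_t-B$. Hence some loop in $L_t$ crosses $\gamma_t$ exactly once.
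\end{proof}

\subsection{Cusps}

If $L_1$ is non-resonant, every singular point of $C$ has a single branch, so the normalization of $C$ is not an immersion. We show that such curves are too rare to matter.

Fix the class $[L]$. A \emph{cuspidal curve at time $t$} is a simple, non-immersed, closed curve $u:\Sigma\to X$ in this class that is $J_{t\Theta+c}$-holomorphic for some $c$. If $\Sigma$ has genus $h$, its \emph{action vectors} are the points of $\bR^{2h}$ given by the areas of disks spanning a basis of $H_1(\Sigma;\bZ)$. There are countably many choices of basis and of areas. In a smooth family of curves each choice extends locally to a smooth map to $\bR^{2h}$. Its derivative along a variation $\eta$ of $u$ is, up to sign,
\begin{equation}\label{derivative.eq}
[u^*\iota_\eta\omega]\in H^1(\Sigma;\bR).
\end{equation}

\begin{lemma}\label{cusp.lem}
Every smooth function on $X$ can be approximated in $C^\infty$ by a function $\Theta$ with the following properties.
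\begin{enumerate}
\item There is no cuspidal curve of genus zero at any time $t\in(0,1]$.
\item For each $h\ge1$, the action vectors of all cuspidal curves of genus $h$, at all times $t\in[0,1]$, form a set $E_h\subset\bR^{2h}$ of measure zero.
\end{enumerate}
\end{lemma}

\begin{proof}
The structures $J_\Theta$ are not generic among almost complex structures, since all their curves are Lagrangian. To account for this we add one parameter. For $t\in(0,2)$, $c\in\bR$ and $|s|<\pi/2$ put
\[
J=\cos s\,J_{t\Theta+c}+\sin s\,I_3 .
\]
Let $\cN_h$ be the space of tuples $(t,c,s,u)$, where $u$ is a simple closed $J$-holomorphic curve of genus $h$ in the class $[L]$, taken up to reparametrization. Any $J$-holomorphic curve satisfies
\begin{equation}\label{tilt.eq}
u^*\omega=\sin s\,dA .
\end{equation}
Since $\omega([L])=0$, in fact $s=0$ throughout $\cN_h$.

Let $D$ be the linearized Cauchy--Riemann operator at $u$, including variations of the complex structure $j$ of the domain. We use the following description of it (\cite{IS}; \cite[Theorem~3]{Wendl}). The cokernel of $D$ is that of a real-linear Cauchy--Riemann operator $D^N$ on the normal line bundle of $u$. If $u$ has $z$ critical points, counted with multiplicity, then the kernel of $D$ modulo automorphisms contains a subspace of real dimension $2z$ consisting of variations tangent to the image of $u$.

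First we check that the linearization becomes surjective when $\Theta$ and $s$ are allowed to vary. Changing $\Theta$ by $\psi$ contributes a term $(\psi\circ u)\,Y$, where $Y$ is a nonzero multiple of $J_{t\Theta+c+\pi/2}\circ du\circ j$. The endomorphism $J_{t\Theta+c+\pi/2}$ maps the tangent plane of $u$ to the normal plane. So $Y$ is a normal-valued $(0,1)$-form that is nonzero wherever $u$ is immersed.

Suppose $\zeta_1\ne0$ and $\zeta_2$ are in the kernel of the adjoint of $D^N$ and are orthogonal to all these terms. Since $u$ is simple, both are pointwise orthogonal to $Y$ on a dense open set. They are sections of a bundle of real rank two, so $\zeta_2=\rho\,\zeta_1$ on some open disk, with $\rho$ real-valued. Both solve the same real-linear Cauchy--Riemann equation, so $d\rho=0$. By unique continuation $\zeta_2$ is a constant multiple of $\zeta_1$. Thus the variations of $u$, $j$ and $\Theta$ span a subspace of codimension at most one.

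The variation of $s$ does not lie in this subspace. Indeed, for a solution of the linearized equation, Equation~\ref{tilt.eq} gives $d(u^*\iota_\eta\omega)=\dot s\,dA$, and integration gives $\dot s=0$. So the full linearization is surjective.

Now let $\Theta$ range over a Banach space of smooth perturbations of the given function. By the Sard--Smale theorem, for generic $\Theta$ every $\cN_h$ is transversely cut out. It is then a smooth manifold of dimension
\[
(2h-2)+3=2h+1 .
\]
At a cuspidal curve its tangent space contains a two-dimensional space of variations tangent to $u$. For $h=0$ this is impossible, which proves~(1). For $h\ge1$, these variations are killed by the map in Equation~\ref{derivative.eq}, since $u$ is Lagrangian. That map therefore has rank at most $2h-1$. By Sard's theorem, the cuspidal curves with $t>0$ contribute a set of measure zero to $E_h$.

It remains to treat $t=0$ and $h\ge1$. Here $c=\arg Z(L)$ and $J_c$ is integrable. Up to a constant, $\omega$ is the real part of a holomorphic two-form $\Omega_c$. Holomorphic maps from curves of genus $h$ are locally parametrized by complex analytic spaces, so they are covered by countably many holomorphic families over complex manifolds. For a variation $\eta$ in such a family, $u^*\iota_\eta\Omega_c$ is a holomorphic one-form that vanishes at the critical points of $u$. The holomorphic one-forms vanishing at a given point have complex dimension $h-1$. So at a cuspidal curve the map in Equation~\ref{derivative.eq} has rank at most $2h-2$, and Sard's theorem applies again.
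\end{proof}

\section{Examples}\label{examples.sec}

The first two examples show when the hypotheses of Theorem~\ref{class.thm} hold. The third shows that indecomposability cannot be dropped.

\begin{example}\label{general.ex}
Let $\gamma$ be a primitive class in a K3 surface. For very general $[\omega]\in\gamma^\perp$, the only integral classes of zero area are the multiples of $\gamma$. Then $\gamma$ is indecomposable over every interval containing its phase. So for such $\omega$, every almost calibrated Lagrangian sphere is Hamiltonian isotopic to a special one.

Suppose $\gamma^2\ge0$. Then $\gamma$ is also nodal for general periods. For $\gamma^2=0$ this says that a general elliptic K3 surface has $24$ nodal fibers. For $\gamma^2>0$ it is the theorem of Chen~\cite{Chen} that all rational curves in the primitive class of a general polarized K3 surface are nodal.
\end{example}

\begin{example}\label{gap.ex}
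Let the periods be arbitrary. The intersection form is negative definite on the orthogonal complement of the $[\omega_j]$. So only finitely many classes have $\omega(\gamma)=0$, $\gamma^2\ge-2$ and $|Z(\gamma)|$ below a given bound. Decomposability over an interval of length less than $\pi$ is therefore decided by a finite computation.

In particular, suppose a class of square $-2$ has no decomposition in which all terms have the same phase $\phi$. Then it is indecomposable over $(\phi-\epsilon,\phi+\epsilon)$, for some $\epsilon>0$ determined by the periods. Any Lagrangian sphere in this class whose angle stays within $\epsilon$ of $\phi$ is Hamiltonian isotopic to a special one, however large its curvature may be.
\end{example}

\begin{example}[cf.~\cite{Thomas}]
Let $S_1$ and $S_2$ be special Lagrangian spheres of the same phase $\phi$ that meet transversely at one point. Replacing the intersection point by a small exact neck of the form $zw=\epsilon$ gives a Lagrangian sphere $S_1\#S_2$ whose angle is arbitrarily close to $\phi$. A special Lagrangian in its class would be a smooth $J_\phi$-holomorphic curve with intersection number $-1$ with $S_1$. No such curve exists.
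\end{example}

\section{Existence of special Lagrangians}

\subsection{Proofs of the theorems}

\begin{proof}[Proof of Theorem~\ref{main.thm}]
We may assume that $\theta_L$ is not constant. Using a tubular neighborhood and a cutoff function, extend $\theta_L$ to a smooth function $\Theta$ on $X$ with the same range. Consider the straightening path of $L_1=L$, with $c_1=0$. By part~(1) of Proposition~\ref{path.prop}, every $L_t$ is almost calibrated.

If the path stopped at some $t_0$, then $L$ would degenerate to a singular cycle of angle $t_0\Theta+c_{t_0}$. By part~(1) again, this function takes values strictly between $\min\theta_L$ and $\max\theta_L$, contrary to stability. So the path reaches a special Lagrangian $L_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{class.thm}]
Extend $\theta_L$ to $\Theta$ as above.

For (i), suppose the straightening path stops, and consider a limiting stable map. It has arithmetic genus one. It contains no nonconstant sphere, because $\pi_2(X)=0$ and the almost complex structure is tamed. Its domain is therefore a smooth torus $\Sigma$, and the convergence is smooth. The map is an unbranched cover, of some degree $m$, of a simple curve $C$ of genus one. Since $C^2=0$, Equation~\ref{adj.eq} shows that $C$ is embedded.

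In a Weinstein neighborhood of $C$, the nearby $L_t$ is then the image of the graph of a closed one-form $\alpha$ on $\Sigma$. If $m>1$, let $\tau$ be a nontrivial deck transformation. It acts trivially on $H^1(\Sigma;\bR)$, so $\alpha-\tau^*\alpha$ is exact and has a zero. This gives a double point of $L_t$, which is absurd. Hence $m=1$ and the limit cycle is smooth, a contradiction. So the path reaches $L_0$. This is an elliptic curve in a complex torus, and hence is linear.

Now let $X$ be a K3 surface and let $[L]$ be indecomposable over $(a,b)$. Consider an irreducible component $C_i$ of any cycle whose angle takes values in $(a,b)$. It has $\omega(C_i)=0$, and $C_i^2\ge-2$ by Equation~\ref{adj.eq}. Also $Z(C_i)$ lies in the open sector over $(a,b)$, as this sector is convex. So every such cycle in the class $[L]$ is irreducible with multiplicity one.

For (ii), Equation~\ref{adj.eq} shows that an irreducible curve of square $-2$ is embedded. So $L$ is stable and Theorem~\ref{main.thm} applies. Two distinct special Lagrangians in the class would be holomorphic for the same complex structure and would intersect negatively. This gives uniqueness.

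For (iv), choose $\Theta'$ close to $\Theta$ and satisfying Lemma~\ref{cusp.lem}. For each small $\xi$, Proposition~\ref{local.prop} gives a representative of $L_\xi$ with angle $\Theta'+c(\xi)$, and this function takes values in $(a,b)$. Suppose its straightening path stops at $t_0$. Then the results of Section~\ref{irred.sec} apply. Let $C$ be the limit and $h$ its geometric genus.

If $L_\xi$ is non-resonant, then by Lemma~\ref{node.lem} every singular point of $C$ has one branch, and $C$ is a cuspidal curve. We cannot have $h=0$. For $t_0>0$ this is excluded by Lemma~\ref{cusp.lem}, and for $t_0=0$ by the hypothesis that $[L]$ is nodal. So $h\ge1$.

Choose loops in the smooth part of $C$ that form a symplectic basis for the homology of the normalization. The corresponding loops in $L_\xi$ have the same intersection numbers. They therefore give linearly independent classes $\gamma^1,\dots,\gamma^{2h}\in H_1(L;\bZ)$. By Equations~\ref{flux.eq} and~\ref{action.eq},
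\[
\bigl(A_L(\gamma^i)+\xi(\gamma^i)\bigr)_{i=1}^{2h}\in E_h \pmod{\Gamma^{2h}} .
\]
For fixed $\gamma^i$ the map $\xi\mapsto(\xi(\gamma^i))$ is a linear surjection onto $\bR^{2h}$. So this condition holds only on a set of measure zero. There are countably many choices of $h$ and of the $\gamma^i$, and the resonant $\xi$ also have measure zero. For all other small $\xi$ the path reaches a special Lagrangian.

For (iii), let $\phi=\arg Z(L)$. For the complex structure $J_\phi$, the class $[L]$ has type $(1,1)$, square zero and positive degree. By Riemann--Roch it moves in a linear system. All members are reduced and irreducible, so this system is a base point free pencil of curves of arithmetic genus one. By Lemma~\ref{rotation.lem} the pencil is a special Lagrangian fibration. If $[L]$ is nodal, its singular fibers are nodal, and it is almost toric as in~\cite{LS}.

Now run the argument for (iv) with $\xi=0$. A singular limit would have $h=0$ by Equation~\ref{adj.eq}, and we excluded this case using only non-resonance. So the path reaches a smooth $J_\phi$-holomorphic curve in the class $[L]$, which is a fiber.
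\end{proof}

In case (iii), pulling back the fibration by the Hamiltonian diffeomorphism exhibits $L$ itself as a fiber of an almost toric fibration of $(X,\omega)$.

\begin{proof}[Proof of Corollary~\ref{smooth.cor}]
Multiplying $\Omega$ by a constant of modulus one, we may assume $Z(L)>0$. Then $[\omega_2]$ and $[\omega_3]$ are orthogonal to $[L]$. By the local Torelli theorem and Yau's theorem, all nearby orthogonal triples of classes with equal squares are realized by nearby hyperk\"ahler structures. Choose one for which $[\omega_2']$ and $[\omega_3']$ are very general in $[L]^\perp$. By Example~\ref{general.ex}, $[L]$ is then indecomposable, and nodal if $L$ has positive genus.

The form $\omega_3'-\omega_3$ is small and is exact near $L$. By Moser's argument, a small isotopy makes $L$ Lagrangian for $\omega_3'$, and it remains almost calibrated. Part~(ii) or~(iv) of Theorem~\ref{class.thm} now gives an isotopy to a special Lagrangian. This is a complex curve by Lemma~\ref{rotation.lem}.
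\end{proof}

\subsection{Other questions}

{\sc Slope stability:} Thomas~\cite{Thomas} conjectured a criterion that depends only on the Hamiltonian isotopy class, in which a connected sum $L_1\#L_2$ is an obstruction only when the phases of $L_1$ and $L_2$ are in the wrong order. That criterion is not proved here. The straightening path may stop at a degeneration whose phases are in the harmless order, and one would need to steer the function $\Theta$ around it.

{\sc Resonant tori:} In an almost toric base, the fibers over the eigenline of a node are resonant, since the vanishing cycle bounds a Lagrangian disk. Sliding the node past such a fiber changes it by a Lagrangian disk surgery (cf.~\cite{Schmitz}). This matches Lemma~\ref{node.lem}. We conjecture that in the setting of Theorem~\ref{class.thm}(iii) every resonant torus is a fiber of an almost toric fibration obtained from the special Lagrangian one by nodal slides.

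{\sc Larger angles:} Proposition~\ref{local.prop} holds for every Lagrangian with vanishing Maslov class. The bound $\max\theta_L-\min\theta_L<\pi$ is needed to bound the area along the path. Without it we do not know whether every Maslov zero torus in a K3 surface is an almost toric fiber.

\end{document}
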